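\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}[1]{\langle #1\rangle}
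\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\title{Chern numbers, localisation and delocalisation for continuous models at arbitrary disorder strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Landau Hamiltonian on $\R^d$, $d$ even, with a random potential that has constant mean, a finite range of dependence and an exponential moment. The potential may be arbitrarily large and the non-zero magnetic field arbitrarily weak. Between any two sufficiently high consecutive Landau levels, and outside a very small set of energies, we prove that the Fermi projection is localised and has the Chern number of the clean system. For potentials of Anderson type we obtain dynamical localisation on entire intervals, and show that it breaks down near every high Landau level. In contrast to the tight-binding approximation, no strength of disorder removes the integer quantum Hall effect from these models.
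\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the existence of topological phases in continuous models when the disorder is not small. In even dimensions, the Fermi projection of a disordered system has an integer Chern number whenever the Fermi energy lies in a region of localisation. For the quantum Hall effect this is the theory of Bellissard, van Elst and Schulz-Baldes~\cite{BES}, which Bourne and Rennie~\cite{BR} developed for continuous models in all dimensions. The theory is conditional. It does not say whether any non-zero Chern number is left once the potential is large enough to close every spectral gap.

In the tight-binding approximation nothing is left. Strong disorder localises the whole spectrum~\cite{AM} and the Chern numbers vanish~\cite{AG, PRR}. For the continuum, Khmelnitskii~\cite{Kh} and Laughlin~\cite{La} argued in 1984 that disorder pushes the delocalised states to higher energies but cannot destroy them. We prove this persistence for potentials with a finite range of dependence.

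Let $d=2s$, let $H_0$ be the Landau Hamiltonian with field strength $B>0$ and levels $E_n=(2n+s)B$, and let $H=H_0+V$. Set
\begin{equation}\label{eq:intervals}
 \delta_n=n^{-1/4}(\log n)^3,\qquad I_n=[E_n+\delta_n,\,E_{n+1}-\delta_n].
\end{equation}
The following summarises Theorems \ref{thm:main}, \ref{thm:dynloc} and \ref{thm:deloc}.

\begin{thm*}
Let $V$ be any stationary random potential with mean zero, a finite range of dependence and a local exponential moment. For all sufficiently large $n$:
\begin{enumerate}
\item For all $E\in I_n$ outside a set of measure at most $\exp(-(\log n)^{3/2})$, the Fermi projection at $E$ decays like a stretched exponential and has Chern number $\binom{n+s}{s}$.
\item If $V$ is of Anderson type, the exceptional set is empty and $H$ is dynamically localised on $I_n$.
\item If $V$ is of Anderson type, dynamical localisation fails at some energy within $2\delta_n$ of $E_n$. For general $V$, within that distance either the localisation moments of the Fermi projections are unbounded or $H$ has a non-random eigenvalue.
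\end{enumerate}
\end{thm*}

So in two dimensions every large integer occurs as a Hall conductance, whatever the strengths of the field and the disorder. Bernoulli, Poisson and Gaussian potentials are included.

The closest earlier work is by Germinet, Klein and Schenker. They prove delocalisation in each Landau band of a two-dimensional Anderson model whose bands are disjoint~\cite{GKS1}, and treat closed gaps for unbounded couplings when the disorder parameter is small~\cite{GKS2}. Localisation in a strong field is due to Combes and Hislop~\cite{CH2} and Wang~\cite{Wa}. These results need the potential to be weak, or the field strong, and we know of no earlier result without such a restriction. Recent results on the stability of indices~\cite{St} and on edge spectrum~\cite{BY} take a mobility gap as a hypothesis.

Our small parameter is the fraction of time that a fast cyclotron orbit spends in one unit cell. In Section \ref{sec:averaging} we combine a commutator bound for this fraction with the noncommutative Khintchine inequality. The outcome is that, with high probability, a box of polynomial size has no spectrum in $I_n$. The narrowing of high Landau levels at the rate $n^{-1/4}$ is known in the physics literature~\cite{RS}, and its counterpart for decaying potentials is proved in~\cite{PRV}. The Khintchine inequality has been used for the weakly disordered Anderson model in~\cite{BDH}.

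Section \ref{sec:msa} contains a short fixed-energy multiscale analysis in the tradition of~\cite{FS, GK}, where we discard energies in place of assuming a Wegner estimate. The good energies then depend on the coupling constant, so the Chern number cannot be found by a homotopy to $V=0$. We therefore run the analysis simultaneously for all truncations of $V$ to rectangles. A bounded truncation changes the Fermi projection by a compact operator, and in Section \ref{sec:chern} the uniformity lets us pass to the limit in the index.

Section \ref{sec:applications} treats dynamical localisation and its breakdown. The results that we quote are collected in Appendix \ref{sec:appendix}.

\section{Random Landau Hamiltonians and their index pairing}

\subsection{Preliminaries on the model}

Fix $d=2s$ and $B>0$. Let $D_j=-i\partial_j-A_j$, where $A_{2j-1}=-Bx_{2j}/2$ and $A_{2j}=Bx_{2j-1}/2$, so that $[D_{2j-1},D_{2j}]=iB$. The operator $H_0=\sum_jD_j^2$ on $L^2(\R^d)$ commutes with the magnetic translations and has eigenvalues $E_m=(2m+s)B$, $m\geq0$. The eigenprojection $\Pi_m$ has an integral kernel with constant diagonal $(B/2\pi)^s\binom{m+s-1}{s-1}$. For real $\theta\in C_c^\infty$ and $\psi\in H^2_{\mathrm{loc}}$, integration by parts gives
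\begin{equation}\label{eq:energy}
 \|\theta D\psi\|^2=\mathrm{Re}\jb{\theta^2\psi,H_0\psi}+\tfrac12\jb{\psi,\Delta(\theta^2)\psi}.
\end{equation}

We write $|x|$ for the supremum norm on $\R^d$ and $\jb{x}=1+|x|$. For $x\in\Z^d$, $\chi_x$ is the indicator function of the cell $Q_x=x+[0,1)^d$. The norm of $L^2(S)$ is $\|\cdot\|_S$.

Throughout, $V$ is a jointly measurable real random field on $\R^d$ with the following properties.
\begin{enumerate}
\item[(V1)] The law of $V$ is invariant under $\Z^d$. There is $r\in\N$ such that the restrictions of $V$ to two sets at distance at least $r$ are independent.
\item[(V2)] There is $W>0$ with $\bE\exp(\|V\chi_0\|_\infty/W)\leq2$.
\item[(V3)] $\bE\,V(x)=0$ for almost every $x$.
\end{enumerate}
A constant mean can be absorbed into the energy. By (V1), $V$ is ergodic under $\Z^d$. \emph{No relation between $B$, $W$ and $r$ is assumed.}

\begin{example}\label{ex:models}
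Let $u$ be bounded with compact support. After subtracting the mean, the hypotheses hold for $\sum_yu(\cdot-y)$ with $y$ running over a homogeneous Poisson process. They hold for the convolution of a smooth $u$ with Gaussian white noise. They also hold for $\sum_{j\in\Z^d}\omega_ju(\cdot-j)$ with bounded i.i.d.\ couplings $\omega_j$, provided that $\bE\,\omega_0=0$ or that $\sum_ju(\cdot-j)$ is constant. In this last example we say that $V$ is \emph{of Anderson type} if $\omega_0$ has a bounded density and $u\geq c\chi_0$ for some $c>0$.

Take $u=\chi_0$ and $\omega_0$ uniform on $[-\lambda,\lambda]$ with $\lambda\geq B$. Then $V$ is close to any given constant in $[-\lambda,\lambda]$ on arbitrarily large cubes. The spectrum of $H$ is therefore almost surely $[E_0-\lambda,\infty)$, and all gaps are closed.
\end{example}

By a \emph{rectangle} we mean a product $R$ of half-open intervals with integer or infinite endpoints. We allow $R=\emptyset$ and $R=\R^d$. Put
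$$
 V_R=V1_R,\qquad H_R=H_0+V_R,\qquad P_{R,E}=1_{(-\infty,E]}(H_R),
$$
and omit $R$ when $R=\R^d$. These operators are well defined, and $\chi_xP_{R,E}$ is almost surely Hilbert--Schmidt, by Lemma \ref{lem:local_trace}. If $R$ is bounded, then $V_R$ is relatively compact, so the spectrum of $H_R$ between Landau levels is discrete.

Constants $C$ depend only on $d$, $B$ and the law of $V$. Constants $C_n$ may also depend on $n$.

\subsection{The Chern number}

Let $\gamma^1,\ldots,\gamma^d$ be anti-commuting self-adjoint unitaries on the graded space $\C^{2^s}$. Let $F(x)$ be the off-diagonal block of $(x\cdot x)^{-1/2}\sum_jx_j\gamma^j$, which is a unitary matrix for $x\neq0$. We regard $F$ as a multiplication operator and write $P$ for $P\otimes1$. If $P$ is a projection on $L^2(\R^d)$ and $[F,P]$ is compact, its \emph{Chern number} is
$$
 \Ch(P)=\pm\Index(PFP+1-P).
$$
We fix the sign so that $\Ch(\Pi_0)=1$, which is possible by Lemma \ref{lem:landau_index} below. Up to this choice of orientation, $\Ch$ is the index pairing of~\cite{BR}.

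Let $\kappa=2(d+1)(d+3)$ and
$$
 \Xi(P)=\sum_{x,y\in\Z^d}\jb{x}^{-d-1}\jb{x-y}^\kappa\,\|\chi_xP\chi_y\|.
$$
We call $P$ \emph{admissible} if $\Xi(P)<\infty$ and every $\chi_xP\chi_y$ is compact.

\begin{lemma}\label{lem:index_cts}
If $P$ is admissible, then $[F,P]$ is compact. Suppose that $P_j$ are admissible with $\sup_j\Xi(P_j)<\infty$, and that $P$ is a projection with $\chi_xP_j\chi_y\to\chi_xP\chi_y$ in norm for all $x,y$. Then $P$ is admissible and $\Ch(P_j)=\Ch(P)$ for all large $j$.
\end{lemma}
\begin{proof}
Since $\|\chi_xP\chi_y\|\leq1$, we may raise the bound $\|\chi_xP\chi_y\|\leq\Xi(P)\jb{x}^{d+1}\jb{x-y}^{-\kappa}$ to the power $1/(2d+2)$. On $Q_x\cup Q_y$ the function $F$ is within $C\jb{x-y}/\jb{x}$ of a constant matrix, and constant matrices commute with $P$. Hence
\begin{align*}
 \|\chi_x[F,P]\chi_y\|&\leq C\,\Xi(P)^{1/(2d+2)}\jb{x}^{-1/2}\jb{x-y}^{-d-2}\\
 &\leq C\,\Xi(P)^{1/(2d+2)}(\jb{x}+\jb{y})^{-1/2}\jb{x-y}^{-d-1}.
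\end{align*}
By the Schur test, the blocks with $\jb{x}+\jb{y}>M$ sum to an operator of norm at most $C\,\Xi(P)^{1/(2d+2)}M^{-1/2}$. The finitely many other blocks are compact, so $[F,P]$ is compact.

In the second statement $P$ is admissible by Fatou's lemma, and the same tail bound shows that $[F,P_j]\to[F,P]$ in norm. Thus the compact self-adjoint operators $T_j=P_j-FP_jF^*$ converge in norm to $T=P-FPF^*$. For $h$ as in Theorem \ref{thm:ASS}, convergence of the eigenvalues gives $\Tr h(T_j)\to\Tr h(T)$. Up to a fixed sign, these traces are the integers $\Ch(P_j)$ and $\Ch(P)$.
\end{proof}

The following computation is standard. We include it for completeness.

\begin{lemma}\label{lem:landau_index}
Let $\Pi=\Pi_0+\cdots+\Pi_n$. Then $\Ch(\Pi)=\binom{n+s}{s}$. Moreover, $\Ch(P_{R,E})=\binom{n+s}{s}$ for every bounded rectangle $R$ and every $E\in(E_n,E_{n+1})$.
\end{lemma}
\begin{proof}
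The kernel of $\Pi$ has Gaussian decay, so $\Pi$ is admissible. Let $X_j$ be the position operators. The guiding centres $Y_{2j-1}=X_{2j-1}+B^{-1}D_{2j}$ and $Y_{2j}=X_{2j}-B^{-1}D_{2j-1}$ commute with all $D_l$, and $[Y_{2j-1},Y_{2j}]=-i/B$. Accordingly $L^2(\R^d)=\calH_Y\otimes\calH_D$, with the $Y_j$ and the $D_j$ acting irreducibly on the respective factors. Here $\Pi=1\otimes\pi$ with $\pi$ of rank $\binom{n+s}{s}$. On $\calH_Y\otimes\C^{2^s}$,
$$
 (Y\cdot\gamma)^2=\sum_{j=1}^s\big(Y_{2j-1}^2+Y_{2j}^2-iB^{-1}\gamma^{2j-1}\gamma^{2j}\big).
$$
This operator has compact resolvent and a one-dimensional kernel. So the odd operator $Y\cdot\gamma$ has index $\pm1$.

Let $\calD=X\cdot\gamma$. As $(X_j-Y_j)\Pi$ is bounded, $\calD'=\Pi\calD\Pi+\Pi^\perp\calD\Pi^\perp$ is a bounded perturbation of $\calD$. On $\Ran\Pi$ it is a bounded odd perturbation of $Y\cdot\gamma\otimes\pi$, so there it has compact resolvent and index $\pm\binom{n+s}{s}$.

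For $b(t)=t(1+t^2)^{-1/2}$ we have
$$
 b(t)=\frac1{2\pi}\int_0^\infty\lambda^{-1/2}\sum_\pm\big(t\pm i\sqrt{1+\lambda}\big)^{-1}\,\mathrm{d}\lambda.
$$
The resolvent identity then writes $(b(\calD)-b(\calD'))\Pi$ as a norm convergent integral of compact operators. The operator $(b(\calD)-\calD|\calD|^{-1})\Pi$ is compact too, because the first factor is a bounded function vanishing at infinity. This proves the first claim.

For bounded $R$ the resolvents of $H_R$ and $H_0$ differ by a compact operator. After increasing $E$ slightly if it is an eigenvalue, a Riesz integral shows that $P_{R,E}-\Pi$ is compact. The index is therefore unchanged.
\end{proof}

\section{Averaging of the disorder in high Landau levels}\label{sec:averaging}

We first show that a state in a high Landau level has little mass in any one cell. The proof uses a Morawetz multiplier.

\begin{lemma}\label{lem:mass}
For all $m\geq0$ and $x\in\Z^d$, $\|\chi_x\Pi_m\chi_x\|\leq C(m+1)^{-1/2}$.
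\end{lemma}
\begin{proof}
By magnetic translation we may take $x=0$. It suffices to bound $\|\chi_0\psi\|^2$ for a normalised Schwartz function $\psi\in\Ran\Pi_m$, since such functions are dense in the unit sphere of $\Ran\Pi_m$.

Choose a smooth bounded $f:\R\to\R$ with bounded derivatives, $f'\geq0$ and $f'\geq1$ on $[-2,2]$. Let $M_j=f(X_j)D_j+D_jf(X_j)$, and let $j'$ be the index with $[D_j,D_{j'}]\neq0$. Then
$$
 i[H_0,M_j]=4D_jf'(X_j)D_j-f'''(X_j)\pm4Bf(X_j)D_{j'}.
$$
The left side has expectation zero in $\psi$, and $\|D\psi\|^2=E_m$. It follows that $\jb{D_j\psi,f'(X_j)D_j\psi}\leq C(1+E_m^{1/2})$ for each $j$. Take $\theta\in C_c^\infty((-2,2)^d)$ with $0\leq\theta\leq1$ and $\theta=1$ on $Q_0$. By Equation \eqref{eq:energy},
$$
 E_m\|\chi_0\psi\|^2\leq E_m\|\theta\psi\|^2\leq\|\theta D\psi\|^2+C\leq C(1+E_m^{1/2}).\qedhere
$$
\end{proof}

\emph{From now on $n$ is larger than a constant depending only on $d$, $B$ and the law of $V$.} We abbreviate $\delta=\delta_n$ and $I=I_n$, and set
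$$
 I'=[E_n+\delta/2,\,E_{n+1}-\delta/2],\qquad g=\sum_{m\geq0}\dist(E_m,I')^{-1}\,\Pi_m.
$$
Then $|H_0-E|^{-1}\leq g\leq2/\delta$ for every $E\in I'$.

\begin{lemma}\label{lem:g}
For $x\in\Z^d$, a bounded rectangle $R$ and $p\geq d$,
$$
 \|\chi_xg\chi_x\|\leq Cn^{-1/2}\delta^{-1},\qquad \Tr(1_Rg^p1_R)\leq C|R|\,n^s(2/\delta)^p,
$$
with $C$ independent of $p$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:mass}, the levels $n$ and $n+1$ contribute at most $Cn^{-1/2}\delta^{-1}$ to the first norm. The other levels contribute at most
$$
 C\sum_{m\neq n,n+1}(m+1)^{-1/2}|m-n|^{-1}\leq Cn^{-1/2}\log n,
$$
which is smaller. For the trace, use $g^p\leq(2/\delta)^{p-d}g^d$ and
$$
 \Tr(1_Rg^d1_R)\leq C|R|\sum_m(m+1)^{s-1}\dist(E_m,I')^{-d}\leq C|R|\,n^{s}\delta^{-d}.\qedhere
$$
\end{proof}

\begin{prop}\label{prop:initial}
Let $R$ be a bounded rectangle and let $N_R$ be the number of eigenvalues of $H_R$ in $I'$, counted with multiplicity.
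\begin{enumerate}
\item $\bE\,N_R\leq C|R|^2n^d$.
\item If $|R|\leq(4n^2)^d$, then $\bP(N_R\neq0)\leq\exp(-2(\log n)^{3/2})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $w_R=\|V_R\|_\infty$. By (V2), $\bE\,w_R^k\leq2|R|\,k!\,W^k$ for $k\in\N$. We use twice that $\Tr(1_RT1_R)^p\leq\Tr(1_RT^p1_R)$ for $T\geq0$ and $p\geq1$, which is Jensen's inequality in an eigenbasis of $1_RT1_R$.

(1) A normalised eigenvector $\psi$ with eigenvalue $E\in I'$ satisfies $\psi=-(H_0-E)^{-1}V_R\psi$. So $1\leq\|gV_R\psi\|^2$. Summing the $s$-th powers over an orthonormal family of eigenvectors gives
$$
 N_R\leq\Tr(V_Rg^2V_R)^s\leq w_R^d\,\Tr(1_Rg^d1_R).
$$
Now apply Lemma \ref{lem:g} and $\delta^{-d}\leq n^s$.

(2) Let $Z=g^{1/2}V_Rg^{1/2}$. If $\psi$ is as above, then $|H_0-E|^{1/2}\psi$ is a fixed vector of an operator of norm at most $\|Z\|$. Hence $N_R\neq0$ implies $\|Z\|\geq1$.

Write $Z=\sum_{Q_x\subset R}Z_x$ with $Z_x=g^{1/2}V\chi_xg^{1/2}$. By (V3) each $Z_x$ has mean zero. By (V1), the $Z_x$ with $x$ in one class modulo $(r+1)\Z^d$ are independent. With $a=\sup_x\|\chi_xg\chi_x\|$ we have $Z_x^2\leq a\,w_R^2\,g^{1/2}\chi_xg^{1/2}$. So within each class
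$$
 \Tr\Big(\sum Z_x^2\Big)^p\leq a^pw_R^{2p}\,\Tr(g^{1/2}1_Rg^{1/2})^p\leq a^pw_R^{2p}\,\Tr(1_Rg^p1_R).
$$
We apply Theorem \ref{thm:khintchine} to each class, and then Minkowski's inequality and Lemma \ref{lem:g}. For integers $p\geq d$ this gives
$$
 \big(\bE\|Z\|^{2p}\big)^{1/2p}\leq Cp^{3/2}(a/\delta)^{1/2}\big(|R|^2n^s\big)^{1/2p}
 \leq Cp^{3/2}(\log n)^{-3}\big(|R|^2n^s\big)^{1/2p}.
$$
Take $p=\lceil(\log n)^{3/2}\rceil$. The right side is then at most $C(\log n)^{-3/4}\leq e^{-1}$, and Markov's inequality gives $\bP(\|Z\|\geq1)\leq e^{-2p}$.
\end{proof}

\section{Multiscale analysis without a Wegner estimate}\label{sec:msa}

\subsection{Scales and good cubes}

For $k\geq0$ and $x\in\Z^d$ let
\begin{gather*}
 L_k=16^kn^2,\qquad q_k=\exp\big(-(3/2)^k(\log n)^{3/2}\big),\\
 \Lambda_k(x)=x+[-2L_k,2L_k)^d,\qquad\Lambda_k^\circ(x)=x+[-L_k,L_k)^d.
\end{gather*}
Given fixed $C,c>0$, for all large $n$ we have
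\begin{equation}\label{eq:scales}
 L_k^Cq_k^c\leq1\quad\text{and}\quad L_k^Ce^{-L_k/W}\leq q_k^2\qquad\text{for all }k\geq0.
\end{equation}

\begin{defn}\label{def:exceptional}
The exceptional set $\calE_n$ consists of those $E\in I$ for which there are $k\geq1$ and a rectangle $R\subset\Lambda_k(0)$ with $\bP\big(\dist(E,\sigma(H_R))<q_k^3\big)>q_k^2$.
\end{defn}

\begin{lemma}\label{lem:exceptional}
The Lebesgue measure of $\calE_n$ is at most $q_0$.
\end{lemma}
\begin{proof}
Fix $k$ and $R$. Since $q_k^3\leq\delta/2$, only eigenvalues in $I'$ matter, and the integral of the probability over $E\in I$ is at most $2q_k^3\,\bE N_R$. So this pair excludes a set of measure at most $2q_k\,\bE N_R$. There are at most $(4L_k+1)^{2d}$ choices of $R$. By Proposition \ref{prop:initial} and Equation \eqref{eq:scales}, the total measure is at most $\sum_{k\geq1}q_k^{3/4}\leq q_0$.
\end{proof}

Fix $E\in I$ and a rectangle $R$, possibly unbounded. We define events that depend only on the restriction of $V$ to $\Lambda_k(x)$. The parameters $E$ and $R$ are suppressed in the notation.

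\begin{defn}
Let $\calA_k(x)$ be the event that $|V|\leq L_k$ almost everywhere on $\Lambda_k(x)$. Let $\calG_0(x)$ be the event that $\calA_0(x)$ occurs and $\dist(E,\sigma(H_{R\cap\Lambda_0(x)}))\geq\delta/2$.

For $k\geq1$ write $L=L_{k-1}$. A radius $\rho\in\{19L,29L\}$ is \emph{good} if $\calG_{k-1}(y)$ occurs for all $y\in x+L\Z^d$ with $\big||y-x|-\rho\big|\leq L$. Then:
\begin{itemize}
\item $\calS_k(x)$ is the event that $\calA_k(x)$ occurs and at least one of the two radii is good;
\item $\calG_k(x)$ is the event that $\calS_k(x)$ occurs and $\dist(E,\sigma(H_{R\cap\Lambda_k(x)}))\geq q_k^3$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:prob}
If $E\in I\setminus\calE_n$, then $\bP(\calG_k(x))\geq1-q_k$ for all $k$, $x$ and $R$.
\end{lemma}
\begin{proof}
By (V2) and Equation \eqref{eq:scales}, $\calA_k(x)$ fails with probability at most $q_k^2$. Together with Proposition \ref{prop:initial}(2), this settles $k=0$.

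Let $k\geq1$ and argue by induction. Each radius involves at most $61^d$ points $y$, so it is bad with probability at most $61^dq_{k-1}$. The two radii depend on $V$ in the regions $16L\leq|\cdot-x|\leq22L$ and $26L\leq|\cdot-x|\leq32L$. These are at distance $4L\geq r$, so the two events are independent.

By stationarity and magnetic translation, the spectrum of $H_{R\cap\Lambda_k(x)}$ has the same law as that of $H_{R'}$ for a rectangle $R'\subset\Lambda_k(0)$. As $E\notin\calE_n$, the spectral condition fails with probability at most $q_k^2$. In total, $\calG_k(x)$ fails with probability at most
$$
 61^{2d}q_{k-1}^2+2q_k^2=61^{2d}q_k^{4/3}+2q_k^2\leq q_k.\qedhere
$$
\end{proof}

\subsection{Decay of solutions}

A \emph{solution} on an open set $\calO$ is a function $\psi\in L^2(\calO)\cap H^2_{\mathrm{loc}}(\calO)$ with $(H_0+V_R-E-i\eta)\psi=0$ for some $\eta\in\R$. None of the estimates in this subsection depends on $\eta$.

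For $\rho>\ell\geq1$, let $S(\rho,\ell)$ be the open shell $\{y:\big||y-x|-\rho\big|<\ell\}$. Choose a smooth function $0\leq\varphi_{\rho,\ell}\leq1$ that equals $1$ for $|y-x|\leq\rho-\ell/2$, vanishes for $|y-x|\geq\rho+\ell/2$, and has first and second derivatives bounded by $C/\ell$. If $|V|\leq w$ on $S(\rho,\ell)$ and $\psi$ is a solution there, then
\begin{equation}\label{eq:cutoff}
 \|[H_0,\varphi_{\rho,\ell}]\psi\|\leq C\ell^{-1}(1+E+w)^{1/2}\,\|\psi\|_{S(\rho,\ell)}.
\end{equation}
To see this, write $[H_0,\varphi]=-2i\nabla\varphi\cdot D-\Delta\varphi$. Then apply Equation \eqref{eq:energy} with $\theta$ supported in the shell and equal to $1$ on the support of $\nabla\varphi$. Taking the real part in that equation removes $\eta$.

\begin{prop}\label{prop:decay}
Write $\Lambda=\Lambda_k(x)$ and $\Lambda^\circ=\Lambda_k^\circ(x)$.
\begin{enumerate}
\item Suppose that $k\geq1$ and $\calS_k(x)$ occurs. Then there is a smooth $\varphi$, compactly supported in the interior of $\Lambda$ and equal to $1$ near the closure of $\Lambda^\circ$, such that every solution $\psi$ on the interior of $\Lambda\setminus\Lambda^\circ$ satisfies
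$$
 \|[H_0,\varphi]\psi\|\leq q_k^{12}\|\psi\|_{\Lambda\setminus\Lambda^\circ}.
$$
\item Suppose that $k\geq0$ and $\calG_k(x)$ occurs. Then every solution $\psi$ on the interior of $\Lambda$ satisfies $\|\psi\|_{\Lambda^\circ}\leq q_k^9\|\psi\|_\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\psi$ is a solution on the interior of $\Lambda$ and that $\varphi$ is smooth with compact support there. Then $\varphi\psi$ is in the domain of $H_{R\cap\Lambda}$ and $(H_{R\cap\Lambda}-E-i\eta)\varphi\psi=[H_0,\varphi]\psi$. Therefore
\begin{equation}\label{eq:invert}
 \|\varphi\psi\|\leq\dist(E,\sigma(H_{R\cap\Lambda}))^{-1}\,\|[H_0,\varphi]\psi\|.
\end{equation}

We start with (2) for $k=0$. Let $\ell=n^{3/2}$ and $L_0+\ell\leq\rho\leq2L_0-\ell$. By Equations \eqref{eq:cutoff} and \eqref{eq:invert},
$$
 \|\psi\|_{\{|y-x|<\rho-\ell\}}\leq C\delta^{-1}n^{-1/2}\|\psi\|_{\{|y-x|<\rho+\ell\}}\leq\tfrac12\|\psi\|_{\{|y-x|<\rho+\ell\}}.
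$$
We can iterate this $\lfloor\sqrt n/2\rfloor$ times, and $2^{-\lfloor\sqrt n/2\rfloor}\leq q_0^9$.

Next assume (2) at scale $k-1$. Let $L=L_{k-1}$, let $\rho$ be a good radius, and consider points $y\in x+L\Z^d$. The shell $S(\rho,L)$ is covered by the cubes $\Lambda^\circ_{k-1}(y)$ with $|y-x|=\rho$, and the corresponding open cubes $\Lambda_{k-1}(y)$ lie in $S(\rho,2L)$. Likewise $S(\rho,2L)$ is covered by the cubes $\Lambda^\circ_{k-1}(y)$ with $\big||y-x|-\rho\big|\leq L$, and the corresponding open cubes $\Lambda_{k-1}(y)$ lie in $S(\rho,3L)\subset\Lambda\setminus\Lambda^\circ$. No point belongs to more than $4^d$ of the cubes $\Lambda_{k-1}(y)$. Hence
$$
 \|\psi\|_{S(\rho,L)}\leq2^dq_{k-1}^9\|\psi\|_{S(\rho,2L)}\leq4^dq_{k-1}^{18}\|\psi\|_{S(\rho,3L)}.
$$
Take $\varphi=\varphi_{\rho,L}$. On $\calA_k(x)$ the factor in Equation \eqref{eq:cutoff} is at most $CL^{-1/2}\leq4^{-d}$. Since $q_{k-1}^{18}=q_k^{12}$, this proves (1) at scale $k$. Equation \eqref{eq:invert} then gives (2) at scale $k$.
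\end{proof}

\begin{cor}\label{cor:resolvent}
Suppose that $k\geq1$ and $\calS_k(x)$ occurs. With $\Lambda,\Lambda^\circ$ as above and real $\eta\neq0$, let $G_\eta=(H_R-E-i\eta)^{-1}$ and $G'_\eta=(H_{R\cap\Lambda}-E-i\eta)^{-1}$. Then
\begin{equation}\label{eq:res1}
 \|1_{\Lambda^\circ}G_\eta1_{\R^d\setminus\Lambda}\|\leq q_k^{12}\eta^{-2},\qquad
 \|1_{\Lambda^\circ}(G_\eta-G'_\eta)1_{\Lambda^\circ}\|\leq q_k^{12}\eta^{-2}.
\end{equation}
If in addition $\dist(E,\sigma(H_{R\cap\Lambda}))\geq\tau>0$, then for $\eta>0$
\begin{equation}\label{eq:res2}
 \eta^2\|G_\eta1_{\Lambda^\circ}\|^2\leq\eta^2\tau^{-2}+q_k^{12}\eta^{-1}.
\end{equation}
\end{cor}
\begin{proof}
Let $f\in L^2(\R^d)$ vanish on $\Lambda\setminus\Lambda^\circ$. By elliptic regularity, $\psi=G_\eta f$ is a solution on the interior of that set. With $\varphi$ from Proposition \ref{prop:decay}(1),
$$
 \varphi\psi=G'_\eta1_{\Lambda^\circ}f+G'_\eta[H_0,\varphi]\psi,
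$$
and the last term has norm at most $q_k^{12}\eta^{-2}\|f\|$. This gives Equation \eqref{eq:res1}. For Equation \eqref{eq:res2}, use $\eta\,G_\eta^*G_\eta=\mathrm{Im}\,G_\eta$ and $\|\mathrm{Im}\,G'_\eta\|\leq\eta\tau^{-2}$.
\end{proof}

\section{Chern numbers at arbitrary disorder strength}\label{sec:chern}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $d=2s$ and $B>0$, and let $V$ satisfy \textup{(V1)--(V3)}. There is $n_0$ such that for each $n\geq n_0$ there is a Borel set $\calE_n\subset I_n$, of measure at most $\exp(-(\log n)^{3/2})$, with the following property. For every $E\in I_n\setminus\calE_n$,
\begin{equation}\label{eq:main_decay}
 \bE\,\|\chi_xP_E\chi_y\|_\HS^2\leq C_n\exp\big(-\tfrac12|x-y|^{1/8}\big),\qquad x,y\in\Z^d,
\end{equation}
and almost surely $P_E$ is admissible with
$$
 \Ch(P_E)=\binom{n+s}{s}.
$$
\end{thm}

The proof needs bounds on the Fermi projections that are uniform in the truncation $R$.

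\begin{lemma}\label{lem:fermi}
Let $E\in I\setminus\calE_n$. For every rectangle $R$, all $x,y\in\Z^d$ and all $k\geq1$,
\begin{gather}
 \bE\,\|\chi_xP_{R,E}\chi_y\|\leq C_n\exp(-|x-y|^{1/8}),\label{eq:fermi1}\\
 \bE\,\big\|1_{\Lambda_k^\circ(0)}\big(P_E-P_{\Lambda_k(0),E}\big)1_{\Lambda_k^\circ(0)}\big\|\leq2q_k.\label{eq:fermi2}
\end{gather}
\end{lemma}
\begin{proof}
Work on $\calG_k(x)$, with the notation of Corollary \ref{cor:resolvent}. Put $q=q_k$ and $\eta=q^5$. The function
$$
 h(t)=1-2\cdot1_{(-\infty,0]}(t)-\tfrac2\pi\arctan(t/\eta)
$$
satisfies $|h(t)|\leq\sqrt2\,\eta/|t-i\eta|$. By the spectral theorem,
$$
 1-2P_{R,E}=h(H_R-E)+\frac1\pi\int_\eta^\infty(G_t+G_{-t})\,\mathrm{d}t,
$$
where the integral converges strongly. The same formula holds for $R\cap\Lambda$ with $G'$ in place of $G$.

Equation \eqref{eq:res2} with $\tau=q^3$ gives $\|1_{\Lambda^\circ}h(H_R-E)\|\leq2q^2$. The spectral condition in $\calG_k(x)$ gives $\|h(H_{R\cap\Lambda}-E)\|\leq\sqrt2q^2$. Integrating either bound of Equation \eqref{eq:res1} contributes at most $q^{12}/\eta=q^7$. Hence on $\calG_k(x)$
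$$
 \|1_{\Lambda^\circ}P_{R,E}1_{\R^d\setminus\Lambda}\|\leq3q^2,\qquad
 \|1_{\Lambda^\circ}(P_{R,E}-P_{R\cap\Lambda,E})1_{\Lambda^\circ}\|\leq3q^2.
$$
Both norms are always at most $1$, so by Lemma \ref{lem:prob} both have expectation at most $2q$. The second bound gives Equation \eqref{eq:fermi2}.

For Equation \eqref{eq:fermi1} we may assume $|x-y|>2L_1$. Choose $k$ with $2L_k<|x-y|\leq2L_{k+1}$. Since $3/2>16^{1/7}$,
$$
 q_k\leq\exp\big(-(|x-y|/32n^2)^{1/7}\big)\leq C_n\exp(-|x-y|^{1/8}).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\calE_n$ from Definition \ref{def:exceptional}. Its measure is bounded by Lemma \ref{lem:exceptional}. We have
$$
 \|\chi_xP_E\chi_y\|_\HS^2\leq\|\chi_xP_E\chi_y\|\,\|\chi_xP_E\|_\HS\,\|P_E\chi_y\|_\HS.
$$
So Equation \eqref{eq:main_decay} follows from H\"older's inequality, Equation \eqref{eq:fermi1} and Lemma \ref{lem:local_trace}.

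Let $P^{(k)}=P_{\Lambda_k(0),E}$. By Equation \eqref{eq:fermi1}, $\sup_k\bE\,\Xi(P^{(k)})<\infty$. Thus, almost surely, every $P^{(k)}$ is admissible and, by Fatou's lemma, $\liminf_k\Xi(P^{(k)})<\infty$. Since $\sum_kq_k<\infty$, Equation \eqref{eq:fermi2} shows that almost surely $\chi_xP^{(k)}\chi_y\to\chi_xP_E\chi_y$ in norm for all $x,y$.

For each such configuration we apply Lemma \ref{lem:index_cts} along a subsequence on which $\Xi(P^{(k)})$ is bounded. It shows that $P_E$ is admissible and that $\Ch(P_E)=\Ch(P^{(k)})$ for some $k$. By Lemma \ref{lem:landau_index}, the latter equals $\binom{n+s}{s}$.
\end{proof}

\begin{remark}[The Chern--Kubo formula]
Since $P_E=P_E^2$, Equation \eqref{eq:main_decay} and the Cauchy--Schwarz inequality give stretched exponential decay of $\chi_xP_E\chi_y$ in the mean trace norm. Hence all iterated commutators of $P_E$ with the $X_j$ lie in every $L^p$-space, $1\leq p<\infty$, of the trace per unit volume $\calT$. This is the Sobolev condition of~\cite[Section 5]{BR}. In the setting of that paper, the integer in Theorem \ref{thm:main} therefore equals, up to the orientation sign,
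$$
 \frac{(2\pi i)^s}{s!}\sum_{\sigma\in S_d}(-1)^\sigma\,\calT\Big(P_E\prod_{j=1}^d[X_{\sigma(j)},P_E]\Big).
$$
For $d=2$ this expression is the Hall conductance in units of $e^2/h$~\cite{BES, GKS2}, and its value is $n+1$. We do not use this formula below.
\end{remark}

\section{Applications to dynamical localisation and delocalisation}\label{sec:applications}

\subsection{Mobility gaps for potentials of Anderson type}

For potentials of Anderson type we need a Wegner estimate whose constant grows polynomially in $n$. We adapt the spectral averaging argument of~\cite{CH1}.

\begin{lemma}\label{lem:wegner}
Let $V$ be of Anderson type. For every bounded rectangle $R$ and every interval $J\subset I'$,
$$
 \bE\,\Tr1_J(H_R)\leq Cn^{d+1}|R|\,|J|.
$$
\end{lemma}
\begin{proof}
Let $w$ be a non-random bound for $|V|$, and let $\psi$ be a normalised eigenvector of $H_R$ with eigenvalue $E\in I'$. Then $w\|1_R\psi\|\geq\|(H_0-E)\psi\|\geq\delta/2$ and $\|D\psi\|^2\leq Cn$.

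Divide each cell $Q_j\subset R$ into $n^d$ cubes $Q$ of side $1/n$. Let $\Theta$ be the projection onto the span of the $n^d|R|$ orthogonal functions $e^{iA(j)\cdot y}1_Q(y)$. Since $|A(y)-A(j)|\leq C$ on $Q_j$, the Poincar\'e inequality applied to $e^{-iA(j)\cdot y}\psi$ on each $Q$ gives
$$
 \|1_R\psi-\Theta\psi\|\leq Cn^{-1}(\|D\psi\|+1)\leq\delta/(4w).
$$
So $\|\Theta\psi\|\geq\delta/(4w)$, and therefore $\Tr1_J(H_R)\leq(4w/\delta)^2\Tr(\Theta1_J(H_R)\Theta)$.

The coupling $\omega_j$ enters $H_R$ through $u(\cdot-j)1_R\geq c\chi_j$. By Theorem \ref{thm:averaging}, each of the normalised basis vectors of $\Ran\Theta$ contributes at most $C|J|$ to the expected trace. Finally, $\delta^{-2}\leq n$.
\end{proof}

\begin{thm}\label{thm:dynloc}
Let $V$ be of Anderson type. For all sufficiently large $n$ the set $\calE_n$ is empty, so that Theorem \ref{thm:main} holds for every $E\in I_n$. Furthermore,
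$$
 \bE\Big(\sup_{|f|\leq1}\big\|\chi_xf(H)1_{I_n}(H)\chi_y\big\|\Big)\leq C_n\exp(-|x-y|^{1/8}),
$$
where the supremum is over Borel functions.
\end{thm}
\begin{proof}
By Lemma \ref{lem:wegner}, the probability in Definition \ref{def:exceptional} is at most $L_k^Cq_k^3\leq q_k^2$. So $\calE_n=\emptyset$.

To pass from one energy to all energies at once we use a two-cube argument of the kind described in~\cite{Chu}. Take $R=\R^d$, $k\geq1$ and $|x-y|\geq5L_k$. Put $q=q_k$, $\eta=q^{1/2}$ and $\tau=q^{1/8}$. For $v\in\{x,y\}$ let
$$
 \sigma_v=\sigma(H_{\Lambda_k(v)}),\qquad J_v=\{E\in I:\dist(E,\sigma_v)\geq2\tau\}.
$$
We discard two events. The first is that, for $v=x$ or $v=y$, the set of $E\in I$ at which $\calS_k(v)$ fails has measure at least $\eta$. By Lemma \ref{lem:prob}, Fubini's theorem and Markov's inequality, this has probability at most $Cq^{1/2}$. The second is that $\sigma_x\cap I'$ and $\sigma_y\cap I'$ are at distance less than $4\tau$. These two sets are independent, so by Lemma \ref{lem:wegner} this has probability at most $L_k^C\tau$. Outside the second event, $I=J_x\cup J_y$.

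Cover $J_v$ by at most $C/\eta$ intervals of radius $\eta$ with centres in $J_v$. Outside the first event, each of them contains an energy $E\in I$ at which $\calS_k(v)$ occurs, and this energy satisfies $\dist(E,\sigma_v)\geq\tau$. The indicator function of the interval is at most $5\eta^2/((t-E)^2+\eta^2)$. Summing Equation \eqref{eq:res2} over the intervals, we obtain
$$
 \|\chi_v1_{J_v}(H)\|^2\leq C\eta^{-1}\big(\eta^2\tau^{-2}+q^{12}\eta^{-1}\big)\leq Cq^{1/4}.
$$
Splitting $I$ into $J_x$ and $I\setminus J_x\subset J_y$ gives, for all $|f|\leq1$,
$$
 \|\chi_xf(H)1_I(H)\chi_y\|\leq\|\chi_x1_{J_x}(H)\|+\|1_{J_y}(H)\chi_y\|\leq Cq^{1/8}.
$$
By Equation \eqref{eq:scales}, the expectation in the statement is at most $q_k^{1/9}$. We conclude by taking the largest admissible $k$, as in Lemma \ref{lem:fermi}.
\end{proof}

\begin{remark}
Consider the model at the end of Example \ref{ex:models}, whose spectrum has no gaps. Its integrated density of states is strictly increasing on $I_n$. Theorem \ref{thm:dynloc} thus gives infinitely many plateaux of the Chern number as a function of the electron density, and not only of the Fermi energy.
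\end{remark}

\subsection{Delocalisation near every high Landau level}

With $\kappa$ as before, define the \emph{localisation moment}
$$
 \calL(E)=\sum_{y\in\Z^d}\jb{y}^\kappa\,\bE\|\chi_0P_E\chi_y\|.
$$
We say that $H$ is \emph{dynamically localised} on an interval $J$ if
\begin{equation}\label{eq:DL}
 \sum_{y\in\Z^d}\jb{y}^\kappa\,\bE\Big(\sup_{|f|\leq1}\|\chi_0f(H)1_J(H)\chi_y\|\Big)<\infty.
\end{equation}
This is much weaker than the bound in Theorem \ref{thm:dynloc}, or than the exponential bound of~\cite{AENSS} used in~\cite{BR}. The deduction of delocalisation from a jump of the Chern number follows~\cite{BES, GKS1}.

\begin{thm}\label{thm:deloc}
Let $V$ satisfy \textup{(V1)--(V3)}. For all sufficiently large $n$, the interval $[E_n-2\delta_n,E_n+2\delta_n]$ contains an energy $E_*$ such that
\begin{enumerate}
\item $\calL$ is unbounded on every neighbourhood of $E_*$, or
\item $E_*$ is an eigenvalue of $H$ with positive probability.
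\end{enumerate}
If $V$ is of Anderson type, then \textup{(2)} does not occur. In that case the interval also contains an energy in no neighbourhood of which $H$ is dynamically localised.
\end{thm}
\begin{proof}
The exceptional sets have measure $o(\delta_n)$. So we can choose $E^-\in I_{n-1}\setminus\calE_{n-1}$ and $E^+\in I_n\setminus\calE_n$ within $2\delta_n$ of $E_n$. Suppose that no point of $J=[E^-,E^+]$ satisfies (1) or (2). By compactness, $\calL$ is bounded on $J$. By stationarity, $\bE\,\Xi(P_E)$ is then bounded on $J$, and each $P_E$ is almost surely admissible.

Translating $V$ by $a\in\Z^d$ conjugates $P_E$ by a magnetic translation. For the index this amounts to replacing $F$ by a translate of $F$. The difference of the two functions vanishes at infinity, so its product with $P_E$ is compact and the index is unchanged. By ergodicity, $\Ch(P_E)$ almost surely equals a constant $c(E)$.

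Let $E^{(j)}\to E$ in $J$. Almost surely $E$ is not an eigenvalue, so $P_{E^{(j)}}\to P_E$ strongly. Since $\chi_xP_{E^+}$ is compact,
$$
 \chi_x(P_{E^{(j)}}-P_E)=\chi_xP_{E^+}(P_{E^{(j)}}-P_E)\longrightarrow0
$$
in norm. By Fatou's lemma, $\Xi(P_{E^{(j)}})$ is almost surely bounded along a subsequence. Lemma \ref{lem:index_cts} shows that $c(E^{(j)})=c(E)$ for infinitely many $j$. As the sequence was arbitrary, $c$ is locally constant, and hence constant, on $J$. But Theorem \ref{thm:main} gives
$$
 c(E^+)-c(E^-)=\binom{n+s-1}{s-1}\neq0,
$$
a contradiction.

Now let $V$ be of Anderson type. Theorem \ref{thm:averaging}, applied to a single energy $E$ and to an orthonormal basis of each $L^2(Q_j)$, shows that $1_{\{E\}}(H)=0$ almost surely. This excludes (2). If every point of $J$ had a neighbourhood satisfying Equation \eqref{eq:DL}, then $J$ itself would satisfy it, by compactness. Since $P_E=P_{E^-}+1_{(E^-,E]}(H)$ and $\calL(E^-)<\infty$ by Equation \eqref{eq:fermi1}, $\calL$ would be bounded on $J$. We have just seen that this is impossible.
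\end{proof}

Alternative (2) cannot be omitted in general, because $V=0$ satisfies our hypotheses.

\section{Concluding remarks}

We close with some comments on what these results do and do not establish.

For non-negative Anderson potentials, a fixed energy interval becomes localised as the coupling constant grows~\cite{AENSS}. The delocalised energies must then move upwards. Theorem \ref{thm:deloc} shows that infinitely many of them remain at every finite coupling, which is the qualitative content of the Khmelnitskii--Laughlin picture. We do not obtain their predicted positions in the range of energies where the broadened Landau levels still overlap.

Our method uses the narrowing of high Landau levels. It does not apply to white noise in two dimensions, where no narrowing is expected, or to odd dimensions, where the clean operator has no gaps at high energy. We have not treated a non-constant periodic mean. Outside the Anderson class we do not know whether the sets $\calE_n$ can be removed.

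Finally, we say nothing about the spectral type within $\delta_n$ of a Landau level. In particular, our results do not decide whether each level carries a single delocalised energy when $d=2$, or an interval of them when $d\geq4$.

\appendix

\section{Summary of the tools used}\label{sec:appendix}

\begin{thm}[Noncommutative Khintchine inequality, \cite{LP, Buch}]\label{thm:khintchine}
Let $p\in\N$, and let $Z_1,\ldots,Z_N$ be independent, mean zero, self-adjoint random elements of the Schatten class of order $2p$ with $\bE\Tr Z_j^{2p}<\infty$. Then
$$
 \bE\Tr\Big(\sum_jZ_j\Big)^{2p}\leq(8p)^p\,\bE\Tr\Big(\sum_jZ_j^2\Big)^p.
$$
\end{thm}

The cited inequality concerns fixed operators multiplied by random signs, and holds with constant $(2p-1)!!\leq(2p)^p$. The form above follows by symmetrisation, which costs a factor $4^p$.

\begin{thm}[\cite{ASS}]\label{thm:ASS}
Let $P$ be a projection and $F$ a unitary such that $T=P-FPF^*$ is compact. Then $PFP+1-P$ is Fredholm, and up to a universal sign its index is $\dim\Ker(T-1)-\dim\Ker(T+1)$. For $0<\lambda<1$ the spaces $\Ker(T-\lambda)$ and $\Ker(T+\lambda)$ have the same dimension. Consequently, up to the same sign, the index is $\Tr h(T)$ for any continuous odd function $h$ that vanishes near $0$ and has $h(1)=1$.
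\end{thm}

\begin{thm}[Spectral averaging, \cite{CH1}]\label{thm:averaging}
Let $K$ be self-adjoint, $\chi$ a projection, and $U$ a bounded operator with $U\geq c\chi$ for some $c>0$. Let $\omega$ be a random variable with a bounded, compactly supported density $\varrho$. There is an absolute constant $C_0$ such that for every interval $J$ and every unit vector $\phi\in\Ran\chi$,
$$
 \bE\jb{\phi,1_J(K+\omega U)\phi}\leq C_0\,c^{-1}\|\varrho\|_\infty|J|.
$$
\end{thm}

\begin{lemma}\label{lem:local_trace}
Assume \textup{(V1)} and \textup{(V2)}. Almost surely, every $H_R$ is essentially self-adjoint on $C_c^\infty(\R^d)$. Moreover, $\bE\|\chi_xP_{R,E}\|_\HS^4\leq Ce^{E/W}$ for all $x$, $R$ and $E$.
\end{lemma}
\begin{proof}
By the Borel--Cantelli lemma, almost surely $V(x)=O(\log(2+|x|))$. A magnetic Schr\"odinger operator with smooth vector potential and a locally bounded potential that is at least $-C(1+|x|^2)$ is essentially self-adjoint on $C_c^\infty$~\cite{LS}.

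Let $t=1/(2W)$, and first let $R$ be bounded. The Feynman--Kac--It\^o formula~\cite{Si} and Jensen's inequality in the time variable bound $\Tr(\chi_xe^{-tH_R}\chi_x)$ by $(4\pi t)^{-s}$ times an average of values of $e^{t|V|}$, with respect to a non-random probability measure. By (V2), its second moment is at most $2(4\pi t)^{-d}$.

For unbounded $R$, the operators $H_{R\cap\Lambda_k(0)}$ converge to $H_R$ in the strong resolvent sense. By Fatou's lemma, the same moment bound holds for $\Tr(\chi_xh(H_R)\chi_x)$ whenever $h\in C_c(\R)$ and $0\leq h(\lambda)\leq e^{-t\lambda}$. Let $h$ increase to $e^{-t\lambda}$ and use $1_{(-\infty,E]}(\lambda)\leq e^{tE}e^{-t\lambda}$.
\end{proof}

\end{document}
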